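\documentclass[a4paper]{article}
\usepackage[inner=30mm,outer=30mm,textheight=225mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\ppirr}{{$\mathbb{P}^2$-irreducible}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\operatorname{val}}

\title{The number of face pairing graphs of\\ minimal 3-manifold triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Up to exponential factors, there are $n^n$ connected 4-valent graphs on $n$ vertices. We prove that, up to exponential factors, exactly $n^{n/6}$ of them are face pairing graphs of closed minimal {\ppirr} triangulations. The number of such triangulations has the same order of growth. Both the upper and the lower bound come from one inequality for coloured vertex links. This inequality also shows that the product of a circle with a closed orientable surface of genus $g\geq2$ has complexity exactly $12g-6$, as conjectured by Martelli and Petronio.
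\end{abstract}

\section{Introduction}

A census of 3-manifold triangulations usually begins by listing 4-valent graphs, and then tries to realise each one as a pattern of face identifications. Time spent on a graph that supports no minimal triangulation is wasted. It is therefore natural to ask how many graphs are really needed.

Burton \cite{B1} proved that the face pairing graph of a closed minimal {\ppirr} triangulation with at least three tetrahedra contains no triple edge, no one-ended chain with a double handle, and (unless it is a double-ended chain) no broken double-ended chain. This removes between 50\% and 62\% of the graphs on three to eleven vertices. He excluded further configurations in \cite{B2}, and with Pettersson \cite{BP} studied the problem of recognising face pairing graphs. No finite list of forbidden subgraphs containing cycles can change the order of growth, since the 4-valent graphs of girth exceeding any fixed constant still number $n^n$ up to exponential factors \cite{Bol}.

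On the asymptotic side, Dunfield and Thurston \cite{DT} showed that a random gluing of tetrahedra is a manifold with probability tending to zero. Chapuy and Perarnau \cite{CP} found the order of growth $n^{n/6}$ for \emph{coloured} triangulations of orientable 3-manifolds, and remarked that the uncoloured case appears harder. A coloured triangulation has at least four vertices, whereas the triangulations in a census have just one, so neither of their bounds applies here.

We determine the order of growth for minimal triangulations. For the lower bound we must prove that a great many triangulations are minimal. Exact complexities are known for only a few infinite families of closed manifolds; see \cite{JRT1,JRT2,JRST,HS}. For Seifert fibred spaces, Martelli and Petronio \cite{MP} gave upper bounds that they conjectured to be sharp, and Jackson \cite{J} found the complexity up to a constant factor when the boundary is non-empty. We prove the conjecture for circle bundles of small Euler number.

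Several ideas are borrowed. Ordering vertices at random and counting components of lower links goes back to the $\mu$-numbers of Bagchi and Datta \cite{BD}, which Murai and Novik \cite{MN} used to bound the rank of the fundamental group of a simplicial manifold. Counting generators in finite covers is the method of rank gradient \cite{AN,L}. Labelling edges by a homomorphism, and simplifying covers, are used for complexity bounds in \cite{JRT1,JRT2}. The observation that local gluings cost only an exponential factor is from \cite{DJ,BZ}. The main new difficulty is to control edges whose endpoints coincide.

Section~\ref{s-prelim} proves the inequality for vertex links. Section~\ref{s-main} derives the main theorems, and Section~\ref{s-enum} applies them to enumeration. Appendix~\ref{a-pieces} describes the triangulated pieces used for the lower bound.

\subsection{Assumptions}

A triangulation is a collection of tetrahedra with faces identified in pairs; it need not be a simplicial complex. We use the following terms as in \cite{B1}.
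\begin{itemize}
\item \emph{Closed:} the underlying space is a closed connected 3-manifold.
\item \emph{\ppirr:} all embedded 2-spheres bound balls, and there are no two-sided projective planes.
\item \emph{Minimal:} no triangulation of the same manifold $M$ has fewer tetrahedra. The number of tetrahedra is then the \emph{complexity} $c(M)$.
\end{itemize}
Graphs may have loops and multiple edges. Graphs and triangulations are counted up to isomorphism, and all implied constants are absolute.

\subsection{Face Pairing Graphs}

The \emph{face pairing graph} of a triangulation has a vertex for each tetrahedron and an edge for each identified pair of faces. Let $\mathcal T_n$ be the set of closed minimal {\ppirr} triangulations with $n$ tetrahedra, and let $\mathcal G_n$ be the set of their face pairing graphs. Each pair of faces can be glued in six ways, so
\begin{equation}\label{e-GT}
|\mathcal G_n|\leq|\mathcal T_n|\leq 6^{2n}|\mathcal G_n|.
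\end{equation}

\begin{theorem}\label{t-main}
There is a constant $C$ such that, for all sufficiently large $n$,
\[ C^{-n}\,n^{n/6}\leq|\mathcal G_n|\leq|\mathcal T_n|\leq C^n\,n^{n/6}. \]
\end{theorem}

The proportion of connected 4-valent graphs that a census needs is thus $n^{-5n/6}$, up to exponential factors. The lower bound rests on the following result.

\begin{theorem}\label{t-complexity}
Let $B$ be a closed surface with $\chi(B)\leq-2$, and let $M$ be a closed {\ppirr} 3-manifold whose fundamental group maps onto $\pi_1(B)$. Then $c(M)\geq 6-6\chi(B)$.
\end{theorem}

For an orientable 3-manifold that is a circle bundle over such a surface $B$, with Euler number $e$, it is proven in \cite{MP} that $c(M)\leq\max\{0,|e|-1+\chi(B)\}+6-6\chi(B)$. This gives the following.

\begin{corollary}
If $|e|\leq1-\chi(B)$ then such a bundle has complexity exactly $6-6\chi(B)$. In particular $c(\Sigma_g\times S^1)=12g-6$, where $\Sigma_g$ is the closed orientable surface of genus $g\geq2$.
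\end{corollary}

\section{Properties of Minimal Triangulations}\label{s-prelim}

Throughout this section $T\in\mathcal T_n$ with $n\geq3$.

\subsection{Short Cycles in the Vertex Link}

We need minimality only through the following facts. Parts (a)--(c) are from \cite[Sections 2.1 and 2.2]{B1}, and part (d) is \cite[Lemma 3.7]{B2}.

\begin{lemma}\label{l-known}
\leavevmode
\begin{itemize}
\item[(a)] $T$ has one vertex and $n+1$ edges, and every edge has degree at least three.
\item[(b)] No face has two sides identified to form a cone, or all three sides identified in the same direction around the face.
\item[(c)] If two distinct faces are joined to form a cone, then the two internal edges of the cone are identified and the cone crosses itself transversely along them.
\item[(d)] If three faces are joined to form a cone with three distinct internal edges, then this cone surrounds a vertex of a single tetrahedron.
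\end{itemize}
\end{lemma}

Let $S$ be the vertex link of $T$, a triangulated 2-sphere. We call the vertices and edges of a link \emph{nodes} and \emph{arcs}. So a node is an end of an edge, an arc is a corner of a face, and a triangle of the link is a corner of a tetrahedron.

\begin{lemma}[Short Cycles]\label{l-short}
\leavevmode
\begin{itemize}
\item[(a)] No arc of $S$ joins a node to itself.
\item[(b)] Suppose that two distinct arcs join the same nodes $u,u'$. Then $u,u'$ are the two ends of one edge $e$, and the arcs are corners of distinct faces $F,G$. In the cyclic order around $e$, the sides of $F$ and $G$ that give these arcs at $u$ separate the sides that give them at $u'$.
\item[(c)] A cycle of three arcs whose nodes belong to three distinct edges bounds a triangle of $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (c) restate Lemma~\ref{l-known}(b) and (d). If two corners of one face joined the same two nodes, then either an edge would be identified with itself in reverse or all three sides would be identified in the same direction. Hence $F\neq G$, and (b) restates Lemma~\ref{l-known}(c).
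\end{proof}

\subsection{Coloured Links}

We create a triangulation $Y$ with many vertices from $T$ in one of two ways.
\begin{itemize}
\item A \emph{cut triangulation} is obtained by ungluing $\kappa\geq1$ pairs of faces. Its edges and vertices are those defined by the remaining gluings. Each vertex link is a connected planar surface with non-empty boundary. There are $6\kappa$ boundary arcs and $6\kappa$ boundary nodes in total, so $Y$ has $O(\kappa)$ vertices. It has at most $n+1+3\kappa$ edges.
\item A \emph{cover} is the regular covering given by a surjection from $\pi_1(T)$ to a group $Q$ with no elements of order two. Each directed edge of $T$ has a \emph{label} $g\in Q$, and its lifts run from $q$ to $qg$ in the vertex set $Q$. All vertex links are copies of $S$, and we consider only the link of the vertex $1$.
\end{itemize}

Let $S_v$ be the link of a vertex $v$ of $Y$. We regard it as lying in a sphere, by filling in any holes. The \emph{colour} of a node is the vertex at the other end of its edge. A node of colour $v$ is called \emph{black}, and its edge is a \emph{loop}. An arc or face is black if all of its nodes or sides are black nodes or loops. We write $2\ell$ for the number of black nodes in the links under consideration. A triangle is \emph{exposed} if its tetrahedron has a boundary face.

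\begin{lemma}[Bigons]\label{l-bigon}
Two non-black nodes of the same colour are joined by at most one interior arc.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{l-short}(b) applies to the images of two such arcs in $S$. In a cover the two nodes then have colours $g$ and $g^{-1}$, so $g=1$. In a cut triangulation, one of the two ways around $e$ from $F$ to $G$ at $u$ crosses no unglued face. On the way it meets one of the sides belonging to $u'$. So the two nodes are the ends of a single edge of $Y$, which is a loop. In either case the nodes are black, a contradiction.
\end{proof}

\begin{defn}[Clusters and Regions]
Keep only those arcs of $S_v$ whose ends have the same colour. The components of the resulting graph are \emph{clusters}.

A face with vertices $v,v,x$, where $x\neq v$, gives two nodes of colour $x$ in $S_v$, which we call \emph{twins}. They are distinct because no face is a cone. A non-black node has a twin precisely when it has a black neighbour. A \emph{region} is a class of the equivalence relation on non-black nodes generated by being twins and by lying in the same cluster. A region is \emph{small} if it has one node and \emph{large} otherwise.

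The graph $H_v$ has the regions as its vertices, two being adjacent if an arc joins them. Adjacent regions have different colours.
\end{defn}

Passing to the other ends of edges exchanges twin pairs with arcs of non-black clusters. It therefore takes each region to a \emph{mirror} region of the same size. In a cover, the mirror of a region of colour $g$ may be viewed in the same link, where it has colour $g^{-1}\neq g$. By Lemma~\ref{l-bigon}, distinct interior faces give distinct twin pairs.

A cluster is a connected plane graph, and we call the boundaries of its complementary discs its \emph{walks}. If the cluster has $r$ nodes then Euler's formula reads
\begin{equation}\label{e-euler}
\frac r2=1+\sum_w\frac{|w|-2}{4}.
\end{equation}
We call $(|w|-2)/4$ the \emph{weight} of the walk $w$. A single node has one walk, of length zero. All other walks have non-negative weight, by Lemma~\ref{l-short}(a).

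\subsection{Exploring a Link}

Fix a component $L$ of $H_v$. We \emph{explore} its regions one at a time. If $S_v$ has a black node, we start with a region that has a black neighbour; this is possible because $S_v$ is connected. Otherwise we start anywhere. We also allow the exploration to start with all the regions of a \emph{good cycle}, meaning a cycle in $L$ whose regions have distinct colours and all have black neighbours.

Each step adds a region adjacent to an explored one. The step is \emph{easy} if the new region is large, or is adjacent to explored regions of two different colours. We take an easy step whenever there is one. Other steps are \emph{forced}.

\begin{lemma}[Forced Steps]\label{l-forced}
Apart from some \emph{exceptional} ones, the forced steps can be \emph{charged} to distinct walks of clusters in $L$ so that the following holds. Each charged walk has length at least four, and every arc leaving the cluster along it ends at a non-black node that is explored later.

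A cut triangulation has $O(\kappa)$ exceptional steps in total. A cover has none if $\ell\geq1$, and at most one if $\ell=0$.
\end{lemma}

\begin{proof}
Consider the moment before a forced step. Call an arc a \emph{frontier arc} if it joins an explored node to an unexplored non-black node. The unexplored end is a small region, so it has no black neighbours, and its explored neighbours all have one colour.

Choose a frontier arc from an explored cluster $K$ to the node being added. In a triangle containing this arc, the third node is not black, and if it is explored then it lies in $K$. So the triangle has exactly two frontier arcs, both leaving $K$. Continuing in both directions gives a strip of triangles, which either ends on the boundary of $S_v$ or closes up along an entire walk $w$ of $K$.

Consecutive unexplored nodes on the strip are adjacent to each other and to $K$. Once one is explored, the next can be added by an easy step. Hence the whole strip is explored before the next forced step, and different forced steps have disjoint strips and different walks.

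If the strip has no exposed triangle and $|w|\geq4$, charge the step to $w$. Only $O(\kappa)$ strips contain exposed triangles. For the other strips, Lemma~\ref{l-bigon} and Lemma~\ref{l-short}(c) leave two possibilities when $|w|\leq3$.
\begin{itemize}
\item The cluster $K$ is a single node, a single arc or the boundary of a single triangle, and the strip surrounds it. Then $K$ has no black neighbours, so it is a whole region, and it has no explored neighbours. This happens only at the first step, in a link with no black nodes.
\item The walk $w$ is a 3-cycle, two of whose nodes are the ends of one edge of $T$. In a cover this is impossible, since they have the same non-black colour. In a cut triangulation they belong to different edges of $Y$. That edge of $T$ has therefore been cut, and both nodes are boundary nodes. By Lemma~\ref{l-bigon}, the interior arcs of non-black clusters that join two boundary nodes form a simple planar graph. So there are $O(\kappa)$ such arcs, each lying on at most two walks. \qedhere
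\end{itemize}
\end{proof}

For a region $\rho$, let $r(\rho)$ be its number of nodes, $f(\rho)$ its number of charged walks, and $d(\rho)$ the number of triangles with all three nodes in $\rho$. Define
\[ \val(\rho)=\frac{r(\rho)}2-\frac{f(\rho)}2-\frac{d(\rho)}4, \]
and define the value of a non-black cluster in the same way. Call a walk \emph{free} if it is not charged and does not bound a triangle. By \eqref{e-euler}, a cluster has value at least $1$ plus the total weight of its free walks. So a single node has value $\frac12$, and any other cluster has value at least $1$. The \emph{surplus} $s(\rho)$ is $\val(\rho)-1$ if $\rho$ is large, and $\val(\rho)-\frac12=0$ if $\rho$ is small. It is never negative.

\begin{lemma}[Surplus]\label{l-surplus}
Let $\rho$ be a region meeting no exposed triangle, in which $b$ nodes have black neighbours.
\begin{itemize}
\item[(a)] If $b\geq3$ then $s(\rho)\geq\frac14$, and if $b\geq4$ then $s(\rho)\geq\frac12$. In all cases $\val(\rho)\geq b/12$.
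\item[(b)] In a cover with $\ell=1$ there are no black faces, and $s(\rho)\geq\frac12$ whenever $r(\rho)\geq3$.
\end{itemize}
\end{lemma}

\begin{proof}
In a cluster with at least three nodes, every walk has length at least three by Lemma~\ref{l-bigon}, and so has weight at least $|w|/12$. Every node with a black neighbour lies on a free walk. This gives $\val(\rho)\geq b/12$.

A region with at least three nodes and at least two clusters has value at least $\frac32$. So suppose that $\rho$ is one cluster with at least three nodes. Two free walks give surplus at least $\frac12$. If there is only one, its length is at least $b$. This proves (a).

If $\ell=1$, a black face would have all three sides on one edge, contradicting Lemma~\ref{l-known}(b). A 3-cycle in $\rho$ would bound a triangle by Lemma~\ref{l-short}(c), and the opposite face of that tetrahedron would be black. So every walk of $\rho$ has length at least four. One of them is free, because $\rho$ has a neighbour that is black or explored earlier. This proves (b).
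\end{proof}

Now put $v$ and its neighbouring vertices in a uniformly random order. Call a region \emph{lower} if its colour precedes $v$. Let $c_L$ be the number of components of the subgraph of $L$ induced by its lower regions.

\begin{lemma}[Lower Components]\label{l-lower}
Let $\varepsilon_L$ be half the number of exceptional steps, plus $\frac12$ if the exploration starts at a small region. Then
\[ 6\,\E[c_L]\leq 2+\varepsilon_L+\sum_{\rho\in L}\Big(\frac{r(\rho)}2-\frac{d(\rho)}4-s(\rho)\Big). \]
If the exploration starts with a good cycle of length $k$, the term $2$ may be replaced by $6/(k+1)$.
\end{lemma}

\begin{proof}
In each lower component, the first region explored is lower and has no previously explored lower neighbour. If the previously explored neighbours of a region have $j$ distinct colours, this event has probability $j!/(j+2)!$. Call six times this probability the \emph{price} of the region. It is $3$ for $j=0$, it is $1$ for $j=1$, and it is at most $\frac12$ for $j\geq2$.

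Allow $1$ for each large region, $\frac12$ for each small region, a further $\frac12$ for each forced step, and a further $2$ or $\frac52$ for the starting region. This covers all the prices, and the total is the stated bound.

A good cycle has one lower component for each lower region followed by a non-lower one, or a single component if all its regions are lower. The expected number is $k/6+1/(k+1)$. Its $k$ regions are large, so this gives the final claim.
\end{proof}

\subsection{Enclosed Components}

The term $2$ in Lemma~\ref{l-lower} occurs once for every component of $H_v$, and there may be many components. We now show how to pay for it.

The \emph{triangles of $L$} are those with a node in $L$; no triangle belongs to two components. We say $L$ is \emph{enclosed} if its triangles are not exposed and do not make up all of $S_v$. A \emph{cap} is a tetrahedron with vertices $v,v,v,x$, where $x\neq v$. Its three nodes of colour $x$ are pairwise twins, and it is a cap \emph{of} the component containing them. Its corner at $x$ is a triangle counted by $d$. Thus $\sum_\rho d(\rho)$, taken over all links under consideration, is the total number of caps of their components.

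\begin{lemma}[Enclosed Components]\label{l-enclosed}
Let $L$ be enclosed, with $t$ caps. Then:
\begin{itemize}
\item[(a)] $t$ is even and positive;
\item[(b)] the walks of black clusters that run along triangles of $L$ have total weight at least $1$, and if $t=2$ there is just one such walk, of length six;
\item[(c)] $\sum_{\rho\in L}s(\rho)\geq\frac12$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a separate copy of the black face of each cap of $L$. From a side of this face, rotate about the corresponding loop, into the cap and onwards, until the next black face is reached. The last tetrahedron crossed is again a cap of $L$. This pairs the sides of our $t$ triangles to form a closed surface $X$, so $t$ is even. The vertices of $X$ correspond to the walks in (b), and the degree of a vertex is the length of its walk.

Some interior arc has a triangle of $L$ on only one side. This arc must be black, and its face is used exactly once in $X$. This proves (a). Let $X_0$ be the component of $X$ containing that face, and let it have $t_0$ triangles. The walks corresponding to $X_0$ have total weight $(t_0-\chi(X_0))/2$, which is at least $1$ if $t_0\geq4$.

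If $t_0=2$ then the two triangles are distinct faces. The vertex degrees of a closed connected surface made from two triangles are $(2,2,2)$, $(1,1,4)$, $(2,4)$, $(1,5)$ or $(6)$. Degree one is excluded by Lemma~\ref{l-short}(a). Degree two gives a walk consisting of two distinct black arcs. By Lemma~\ref{l-short}(b), another corner of one of these black faces lies between them at a node, which is impossible along a walk of a black cluster. So there is a single vertex, of degree six. This proves (b).

For (c), take two caps of $L$. If their nodes lie in different regions, each region has surplus at least $\frac14$ by Lemma~\ref{l-surplus}(a). Suppose they lie in one region, of colour $x$. If the two caps had the same three nodes, their corners at $x$ would share all three arcs by Lemma~\ref{l-bigon}, giving edges of degree two. So this region has $b\geq4$, and Lemma~\ref{l-surplus}(a) applies again.
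\end{proof}

Let $m_2$ and $m_4$ count the enclosed components with $t=2$ and $t\geq4$. By Lemma~\ref{l-enclosed}(c), the quantity $2-\sum s(\rho)-t/4$ is at most $1$ for the first kind and at most $\frac12$ for the second. Suppose there are $m_0$ other components. Summing Lemma~\ref{l-lower}, and cancelling the terms $t/4$ against the terms $d/4$, gives
\begin{equation}\label{e-sum}
6\sum_L\E[c_L]\leq\frac12\sum_\rho r(\rho)+m_2+\frac{m_4}2+2m_0+\sum_L\varepsilon_L .
\end{equation}
Applying \eqref{e-euler} to the black clusters, Lemma~\ref{l-enclosed}(b) gives
\begin{equation}\label{e-black}
m_2+m_4\leq\ell-1\qquad\text{unless } m_2+m_4=0.
\end{equation}

\section{Main Results}\label{s-main}

Section~\ref{s-upper} uses cut triangulations to bound $|\mathcal T_n|$ from above. Section~\ref{s-tets} uses covers to bound complexity from below, and Section~\ref{s-many} constructs many triangulations attaining these bounds.

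\subsection{The Upper Bound}\label{s-upper}

\begin{theorem}\label{t-upper}
$|\mathcal T_n|\leq2^{O(n)}n^{n/6}$.
\end{theorem}

\begin{proof}
Let $n$ be large, let $T\in\mathcal T_n$, and put $R=\lceil\log^2n\rceil$. The dual graph of $S$ is a planar cubic graph on $4n$ vertices. By the planar separator theorem \cite{LT}, we can delete $O(n/\sqrt R)$ of its edges so that every component has at most $R$ vertices. Unglue the faces of $T$ containing the corresponding arcs. This gives a cut triangulation $Y$ with $\kappa=O(n/\log n)$ in which every link has at most $R$ triangles.

\medskip\noindent\emph{Choosing an order.}
Call the walks of the $m_2$ enclosed components with two caps \emph{hexagons}. Let $\ell_1$ be the number of loops lying in these caps, and put $\ell_2=\ell-\ell_1$. The arcs of the hexagons form a plane graph on $2\ell_1$ nodes, in which each hexagon is still a walk. So $m_2\leq\ell_1$ by \eqref{e-euler}. Together with \eqref{e-black} this gives $m_2+m_4/2\leq\ell-\ell_2/2$.

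Every component that is not enclosed has an exposed triangle, so $m_0=O(\kappa)$. Also $\sum\varepsilon_L=O(\kappa)$ by Lemma~\ref{l-forced}. Finally $\frac12\sum r(\rho)+\ell$ is the number of edges of $Y$. By \eqref{e-sum}, some ordering of the vertices of $Y$ therefore satisfies
\begin{equation}\label{e-order}
h:=\sum_Lc_L\leq\frac n6-\frac{\ell_2}{12}+O(\kappa).
\end{equation}

\noindent\emph{Recording $T$.}
A \emph{flag} is a tetrahedron with its vertices ordered. Equivalently it is a triangle, arc and node of a link that are mutually incident. The links alone tell us how to exchange the second and third vertices of a flag, how to exchange the third and fourth, and how to cross the face spanned by the first three. To recover $Y$ we need only the \emph{reversal} of each flag, which exchanges the first two vertices.

Call an edge \emph{known} if we know the reversals of all flags whose first two vertices span it. There are two rules.
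\begin{itemize}
\item One reversal makes its edge known, since we can then move around both ends of the edge in step.
\item If two sides of a face are known then so is the third. Indeed, we can pass from $abcd$ to $bacd$ through $acbd$, $cabd$, $cbad$ and $bcad$, reversing only along $ac$ and $bc$.
\end{itemize}

We record the following data. Specifying any subset of the flags costs a factor of only $2^{24n}$.
\begin{enumerate}
\item The list of links. Planar maps are exponentially many \cite{Tut}, so there are $2^{O(n)}$ choices.
\item The sides of arcs that lie along hexagons. For each hexagon we also record the reversals along the loops of its two caps. The six corners involved are the triangles on the arcs of the hexagon, so there are $O(1)$ choices per hexagon and $2^{O(n)}$ in all.
\item One reversal for each of the other $\ell_2$ loops. A flag and its reversal here lie in the same link, so there are at most $2^{O(n)}(6R)^{\ell_2}$ choices.
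\item One reversal at a node of each of the $h$ lower components. There are at most $2^{O(n)}(24n)^h$ choices.
\item The $\kappa$ gluings that turn $Y$ back into $T$. There are at most $2^{O(n)}(24n)^\kappa$ choices.
\end{enumerate}

Items 2 and 3 make all loops known. Suppose that all edges between vertices preceding $v$ are known. If two lower nodes of $S_v$ are twins or are adjacent, they lie on two sides of a face whose third side is a loop or joins two earlier vertices. So if one of their edges is known, the other is too. By item 4, all edges from $v$ to earlier vertices become known. By induction the record determines $Y$, and hence $T$.

For large $n$ we have $(6R)^{12}\leq24n$, and $(24n)^{O(\kappa)}=2^{O(n)}$. So \eqref{e-order} bounds the number of records by $2^{O(n)}n^{n/6}$.
\end{proof}

\subsection{Lower Bounds on Complexity}\label{s-tets}

Let $B$ be a closed 2-orbifold whose only singular points, if any, are cone points of odd order. Assume that its orbifold Euler characteristic satisfies $\chi\leq-2$. Its orbifold fundamental group $Q$ is residually finite, virtually torsion-free, and has no elements of order two. A torsion-free subgroup of finite index $D$ is the group of a closed surface of Euler characteristic $D\chi$, and so has rank $2-D\chi$. By Schreier's formula, $Q$ needs at least four generators.

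Let $T\in\mathcal T_n$ triangulate $M$, and suppose that $\pi_1(M)$ maps onto $Q$. The face pairing graph shows that $n+1$ generators suffice, so $n\geq3$. We apply Section~\ref{s-prelim} to the corresponding cover, writing $H=H_1$. We say that $Q'\leq Q$ is \emph{$N$-deep} if it is normal, torsion-free, of finite index, and contains no non-trivial product of at most $N$ labels. Such subgroups exist for every $N$. We write $D$ for the index and $T'$ for the corresponding $D$-vertex cover of $T$.

Add edges to $H$ between regions of the same colour. Let $\mu$ be the expected number of components induced by the lower regions in this enlarged graph.

\begin{lemma}\label{l-rank}
$\mu>1-\chi$.
\end{lemma}

\begin{proof}
Let $Q'$ be 2-deep, so that distinct labels lead from a vertex of $T'$ to distinct vertices. Order the vertices of $T'$ at random. At each vertex, select one edge from each lower component of the enlarged graph. The selected edges form a spanning subgraph $\Gamma$ with $D\mu$ edges on average.

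We claim that each edge of $T'$ can be replaced by a path in $\Gamma$ with the same ends and the same product of labels. For loops the empty path will do. For other edges, use induction on the later endpoint $v$. Two lower nodes of the same colour have the same label and the same far endpoint. Two adjacent lower nodes differ by an edge between vertices preceding $v$. So the claim spreads from the selected edge to its whole lower component.

Thus $\Gamma$ is connected and $\pi_1(\Gamma)$ maps onto $Q'$. Comparing ranks and averaging gives $D\mu-D+1\geq2-D\chi$.
\end{proof}

\begin{lemma}\label{l-mu}
If $H$ is disconnected then $6\mu\leq n$. If $H$ is connected then
\[ 6\mu\leq\begin{cases}n+4-\sigma&\text{if }\ell=0,\\ n+3-\ell-\sigma&\text{if }\ell\geq1,\end{cases} \]
where we may take the \emph{saving} $\sigma$ to be any one of the following:
\begin{itemize}
\item[(i)] the total surplus;
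\item[(ii)] the sum of $1$ for each large region and $\frac12$ for each small region whose colour is shared by a previously explored region;
\item[(iii)] $2-6/(k+1)$, if there is a good cycle of length $k$.
\end{itemize}
In particular, $c(M)\geq-6\chi$.
\end{lemma}

\begin{proof}
We have $\frac12\sum r(\rho)=n+1-\ell$. If $H$ is disconnected then $\ell\geq1$ and every component is enclosed, so the claim follows from \eqref{e-sum} and \eqref{e-black}. If $H$ is connected we use Lemma~\ref{l-lower}, in which $\varepsilon_L=0$ for $\ell\geq1$ and $\varepsilon_L\leq1$ for $\ell=0$. For (ii), such a region is never the first in its component of the enlarged graph, so its price can be omitted. The last statement follows from Lemma~\ref{l-rank}.
\end{proof}

This leaves only an additive constant to be determined. We have two tools for this. The first is the \emph{ring} of a loop of degree $k$, meaning the cyclic sequence of the $k\geq3$ neighbours of one of its nodes. Suppose there are no black faces. Then the nodes of the ring are non-black and come from $k$ distinct twin pairs, and consecutive nodes lie in equal or adjacent regions. In particular, the ring visits a region at most once unless that region has three nodes with black neighbours. The second tool is the following.

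\begin{lemma}[Forests]\label{l-forest}
Let $Q'$ be 2-deep and let $\Phi$ be a forest in the 1-skeleton of $T'$. Then at least $-6D\chi$ tetrahedra of $T'$ contain no edge of $\Phi$.
\end{lemma}

\begin{proof}
The manifold $M'$ underlying $T'$ is {\ppirr}, since this property passes to finite covers \cite{MSY}. Its fundamental group maps onto $Q'$, so $c(M')\geq-6D\chi$ by Lemma~\ref{l-mu}.

Extend $\Phi$ to a spanning tree, and remove the open 2-cells dual to its edges from the dual 2-skeleton of $T'$. The complement of what remains is an open ball, so we obtain an almost simple spine of $M'$. Its true vertices lie in tetrahedra containing no edge of the tree. For a closed {\ppirr} manifold other than $S^3$, $\mathbb{R}P^3$ and $L(3,1)$, every almost simple spine has at least $c(M')$ true vertices \cite{Mat,MP2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-complexity}]
Here $B$ is a surface. If $6\mu\leq n+1$ then Lemma~\ref{l-rank} gives $6-6\chi<n+1$, as required. So assume that $6\mu>n+1$. By Lemma~\ref{l-mu}, $H$ is connected and $\ell\leq1$.

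Suppose that $\ell=1$, so that every saving is less than $1$. No region has three or more nodes, since by Lemma~\ref{l-surplus}(b) it and its mirror would have total surplus at least $1$. No two large regions have the same colour. Hence the ring of the loop is a good cycle, and its length $k$ satisfies $2-6/(k+1)<1$. Thus $k\leq4$. Since consecutive colours on the ring differ, exactly $k$ tetrahedra of $T$ contain the loop, and each contains it once. If $\ell=0$, put $k=0$.

The group $Q$ is left-orderable \cite{BRW}. Direct each non-loop edge so that its label is positive, and let $Q'$ be $N$-deep with $N\geq2$. Each vertex of $T'$ has $n+1-\ell$ outgoing edges. Let each vertex choose one of these, uniformly and independently, and put $p=1/(n+1-\ell)$.

A tetrahedron with no loop has six distinct edges. Their tails are three of its vertices, with multiplicities $3$, $2$ and $1$, so $11$ pairs of them have different tails. A tetrahedron with one loop has five other edges, which are distinct because no face is a cone; these form only $10$ pairs. By inclusion-exclusion, the expected number of tetrahedra containing a chosen edge is at least $D\gamma$, where
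\[ \gamma=(6n-k)p-11np^2>6-\frac{17}n . \]
(For $\ell=0$ we have $\gamma>6-17/(n+1)$, and for $\ell=1$ we have $\gamma\geq6-15/n$.)

Each component of the chosen subgraph contains exactly one cycle, which is directed. The product of its labels is a positive element of $Q'$, so its length exceeds $N$. Deleting at most $D/N$ edges therefore leaves a forest, and this affects at most $6nD/N$ tetrahedra. Applying Lemma~\ref{l-forest} and letting $N\to\infty$, we obtain
\[ -6\chi\leq n-\gamma<n-6+\frac{17}n . \]
Since $-6\chi\geq12$, this gives $(n-1)(n-17)>0$, so $n\geq18$. Then $17/n<1$, and hence $n\geq6-6\chi$.
\end{proof}

To obtain the lower bound of Theorem~\ref{t-main} in every residue class of $n$, we also need a version that allows cone points.

\begin{theorem}\label{t-cone}
There is an absolute constant $n_0$ such that, for $B$ and $M$ as above, if $n=c(M)\geq n_0$ then $n>6-6\chi-\frac45$.
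\end{theorem}

\begin{proof}
By Lemma~\ref{l-rank} we may assume that $6\mu>n+\frac45$. Then $H$ is connected and $\ell\leq2$.

If $\ell=2$, every saving is less than $\frac15$. By Lemma~\ref{l-surplus}(a), no region has three nodes with black neighbours. So there are no caps, and hence no black faces, since $S$ is not entirely black. No two large regions share a colour. The ring of a loop is therefore a good cycle, which saves at least $\frac12$. This is a contradiction.

If $\ell=1$, every saving is less than $\frac65$. By considering mirrors, we see that at most two regions have three or more nodes, and that no two large regions share a colour. These two regions have bounded value, so by Lemma~\ref{l-surplus}(a) they contain boundedly many twin pairs. The ring therefore visits them boundedly often, and visits every other region at most once. If the ring were sufficiently long, it would pass through seven consecutive regions that it visits only once. The rest of the ring would complete these to a good cycle of length at least seven, saving at least $\frac54$. So the loop has bounded degree.

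Thus $\ell\leq1$, and only $O(1)$ tetrahedra contain a loop. Every node of a large region lies on an edge that shares a face with the loop, so regions have bounded size. By saving (ii), only $O(1)$ regions share any one colour. Hence, for a 2-deep subgroup, the non-loop edges of $T'$ form a connected regular graph of degree $2n+O(1)$ with bounded edge multiplicities.

Let $\Phi$ be a uniform spanning tree of this graph. An edge lies in $\Phi$ with probability equal to its effective resistance; see \cite[Chapters 2 and 4]{LP}. Identifying all vertices other than its two ends shows that this resistance is at least $p=1/(n+O(1))$. Deleting other edges can only increase it. So a tetrahedron with six distinct non-loop edges avoids $\Phi$ with probability at most $(1-p)^6$. Lemma~\ref{l-forest} now gives
\[ -6\chi\leq n-(n-O(1))\big(1-(1-p)^6\big)=n-6+O(1/n), \]
which proves the claim for large $n$.
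\end{proof}

\subsection{Constructing Minimal Triangulations}\label{s-many}

\begin{proof}[Proof of Theorem~\ref{t-main}]
By Theorem~\ref{t-upper} and \eqref{e-GT}, it remains to bound $|\mathcal T_n|$ from below. Every large $n$ can be written as
\[ n=12g-6+6i+4j+5k,\qquad i,k\in\{0,1\},\quad j\in\{0,1,2\}, \]
with $g\geq(n-13)/12$.

Take any one-vertex triangulation $P$ of $\Sigma_g$; it has $4g-2$ triangles. Choose $i+j+k$ of its edges. Cut along each in turn, and glue two sides of a new triangle to the two sides of the cut. Close off the third side with a one-triangle M\"obius band ($i$ times), a disc with a cone point of order three ($j$ times), or a disc with a cone point of order five ($k$ times). After each such operation there is again just one vertex. The resulting orbifold $B$ has
\[ 6-6\chi=12g-6+6i+4j+\tfrac{24}5k=n-\tfrac k5 . \]

Replace each triangle by the three-tetrahedron prism of Appendix~\ref{a-pieces}. Replace the discs of orders three and five by the solid tori with one and two tetrahedra described there. Glue the annuli as the sides are glued in $B$, preserving the direction of the fibres. This gives a triangulation $T$ with exactly $n$ tetrahedra.

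All gluings preserve fibres. The vertical edges become a single edge, and a neighbourhood of this edge is a cyclic union of sectors times $S^1$, so it is an ordinary fibre. Hence $T$ triangulates a Seifert fibred space $M$ over $B$. This manifold is covered by $\mathbb R^3$, so it is {\ppirr}, and its fundamental group maps onto that of $B$. Lemma~\ref{l-mu} shows that $c(M)\geq n_0$ once $n$ is large. Theorem~\ref{t-cone} then gives $c(M)>n-\frac k5-\frac45\geq n-1$. So $T$ is minimal.

The number of rooted one-vertex triangulations of $\Sigma_g$ is \cite{BV}
\[ \frac{2\,(6g-3)!}{12^g\,g!\,(3g-2)!}\geq\frac{(2g-1)!}{12^g}\geq2^{-O(n)}n^{n/6}. \]
Forgetting the root loses a factor of $O(n)$. We can read $P$ off from $T$ once we have marked the vertical edge, the prisms and the added pieces, and there are $2^{O(n)}$ possible markings. Hence $|\mathcal T_n|\geq2^{-O(n)}n^{n/6}$.
\end{proof}

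\section{Enumeration of 3-Manifold Triangulations}\label{s-enum}

The enumeration algorithms of \cite{B1,B2} begin with all connected 4-valent graphs on $n$ vertices, of which there are $n^n$ up to exponential factors. The proof of Theorem~\ref{t-upper} gives a way to avoid this.

\subsection{Generating Candidates}

\begin{algorithm}\label{a-gen}
Given a large $n$, proceed as follows.
\begin{enumerate}
\item List all records of the form used in the proof of Theorem~\ref{t-upper}, with parameters obeying the bounds found there.
\item For each record, apply the two rules for known edges until no more reversals can be deduced.
\item If the result is a complete and consistent description of a closed 3-manifold triangulation, output it together with its face pairing graph.
\end{enumerate}
\end{algorithm}

Steps 2 and 3 take polynomial time per record, so Theorem~\ref{t-main} has the following consequence.

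\begin{corollary}
Algorithm~\ref{a-gen} runs in time $2^{O(n)}n^{n/6}$, and its output includes every member of $\mathcal T_n$ and of $\mathcal G_n$. Up to an exponential factor, no algorithm that lists either set can be faster.
\end{corollary}

\subsection{Limitations}

The output of Algorithm~\ref{a-gen} also contains repetitions and unwanted triangulations. The tests of \cite{B1,B2} can remove some of these, and minimality must still be checked separately. Our exponential factors are large, and we claim no practical gain at the sizes of current censuses.

Theorem~\ref{t-main} counts graphs and triangulations, not manifolds. The triangulations of Section~\ref{s-many} represent few distinct manifolds. For the number of closed {\ppirr} manifolds of complexity $n$ we therefore obtain the upper bound $2^{O(n)}n^{n/6}$, but no matching lower bound.

\appendix
\section{Useful Pieces}\label{a-pieces}

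The pieces below are standard; they correspond to bricks used in \cite{MP}.

The \emph{prism} over a triangle $abc$ consists of the tetrahedra
\[ a_0b_0c_0a_1,\qquad a_1b_0c_0b_1,\qquad a_1b_1c_0c_1, \]
with face $a_1b_1c_1$ glued to $a_0b_0c_0$. It is a product of the triangle with a circle, and its \emph{vertical edges} $a_0a_1$, $b_0b_1$ and $c_0c_1$ are directed fibres. Over each side of the triangle lies an annulus made from two faces, such as $a_0a_1b_0$ and $b_0b_1a_1$. The three annuli are isomorphic. Exchanging the two faces just listed, with their vertices in the order given, swaps the two boundary circles and preserves their directions. So any two such annuli can be glued, with either matching of their boundary circles, by a simplicial map preserving fibres and their directions.

The one-tetrahedron layered solid torus has a boundary consisting of two faces, whose three edges meet a meridian disc $1$, $2$ and $3$ times \cite{JR}. Layering a second tetrahedron on the first of these edges changes the numbers to $2$, $3$ and $5$. Declare the last edge to be vertical in each case. Cutting the boundary along this edge gives an annulus of the type above. Its fibration extends over the solid torus with one exceptional fibre, of order three or five respectively.

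\end{document}
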